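\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{enumitem}

\newcommand{\bF}{\mathbf{F}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\Spec}{\mathrm{Spec}}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{coro}[subsubsection]{Corollary}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[subsubsection]{Remark}

\begin{document}
\title{Frobenius lifts and the $p$-ranks of divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the dimension of any family of linearly equivalent divisors on a projective variety in characteristic $p$ by the mod $p$ cohomology of the complement of its general member. This determines the dimensions of all the $p$-rank strata in every complete linear system on a toric variety, a flag variety, an ordinary abelian variety or a Calabi--Yau variety of height one. The same method gives a Bertini theorem without separability hypotheses on Frobenius split varieties, and the dimensions of the analogous strata in moduli of Calabi--Yau varieties.
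\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
Let $k$ be an algebraically closed field of characteristic $p>0$. A family of varieties over $k$ is stratified by the stable rank of the Hasse--Witt matrix, or $p$-rank. When the matrix has size $g$, one expects the locus of $p$-rank $s$ to have codimension $g-s$. This is a theorem of Koblitz~\cite{Koblitz} and Norman--Oort~\cite{Norman-Oort} for the moduli of abelian varieties, and of Faber--van der Geer~\cite{Faber-vdGeer} for the moduli of curves.

Here we treat the corresponding problem for linear systems of divisors, in any dimension. Our main result is an inequality which holds on every projective variety:

\begin{thmx}\label{thm:A}
Let $X$ be a projective variety of dimension $n$, and let $U\subset X$ be an open subset with $H^n_c(U,\bF_p)\neq 0$. Let $V$ be a subvariety of a linear system on $X$. Then a general divisor $D\in V$ satisfies
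\[
\dim_{\bF_p} H^n_c(U\smallsetminus D,\bF_p)\geq \dim V+1.
\]
\end{thmx}

A few comments on the terms are in order. Varieties are integral, and cohomology with coefficients in $\bF_p$ is \'etale. By the \emph{$p$-rank} of an effective Cartier divisor $D\subset X$ we mean the dimension of $H^n_c(X\smallsetminus D,\bF_p)$. If $D$ lies in the linear system $|L|$, this is the stable rank of the Hasse--Witt operator of $D$ on $H^n(X,L^{-1})$. When $H^{n-1}(X,\sO_X)$ and $H^n(X,\sO_X)$ vanish, it is the stable rank of Frobenius on $H^{n-1}(D,\sO_D)$, and so for a smooth curve on such a surface it is the usual $p$-rank.

An \emph{ordinary boundary} on a normal projective variety $X$ is an effective anticanonical Weil divisor $B$, possibly zero, such that $H^n_c(X\smallsetminus B,\bF_p)\neq 0$. Toric varieties, flag varieties, Schubert varieties, ordinary abelian varieties and Calabi--Yau varieties of height one all have ordinary boundaries. For these the inequality is sharp, and it settles the problem:

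\begin{thmx}\label{thm:B}
Let $X$ be a normal projective variety of dimension $n$ with an ordinary boundary, and let $L$ be any line bundle on $X$. Put $N=h^0(X,L)$ and $g=h^n(X,L^{-1})$, and let $0\leq s\leq g$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The divisors of $p$-rank at most $s$ form a closed subset of $|L|$ of pure dimension $N-1-g+s$. It is empty only if this number is $-1$, and the divisors of $p$-rank exactly $s$ are dense in it.
\item If $X$ is a flag variety $G/P$ with $n\geq 2$ and $L$ is ample, then this subset is non-empty and the general member of each of its components is smooth. In particular, $|L|$ has smooth members of every $p$-rank from $0$ to $g$.
\end{enumerate}
\end{thmx}

There is no restriction on $p$, and in (i) there is no positivity assumption on $L$. For example, take an ample linear system of curves of arithmetic genus $\gamma$ on an ordinary K3 surface, and let $0\leq t\leq\gamma$. Then the curves $D$ with $\dim H^1(D,\bF_p)\leq t$ form a family of dimension exactly $t$. On an arbitrary normal variety we get the dimensions of the strata only up to an error of lower order (corollary~\ref{coro:asymptotic}). We prove nothing about the number of their components.

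The study of these strata goes back to Koblitz~\cite{Koblitz}. For linear systems, the published results we know of concern the open stratum. The generic invertibility of the Hasse--Witt matrix of a projective hypersurface is proved in Miller~\cite{Miller}, Koblitz~\cite{Koblitz}, Illusie~\cite{Illusie} and Adolphson--Sperber~\cite{Adolphson-Sperber}; for toric and flag varieties, see Huang--Lian--Yau--Yu~\cite{HLYY}. The lower strata have been described for moduli of curves, as in~\cite{Faber-vdGeer}, Glass--Pries~\cite{Glass-Pries} and Pries--Zhu~\cite{Pries-Zhu}.

It may help to say why the familiar methods do not give theorem~\ref{thm:B}. Purity bounds the dimension of a stratum from below, so the difficulty is the upper bound. For curves this is obtained by degenerating to curves of lower genus, and there is no comparable description of the boundary for divisors of higher dimension. Exhibiting a monomial in the Hasse--Witt determinant, as in~\cite{Adolphson-Sperber}, says something only about the generic point. Tangent spaces are of little use, because the natural equations of the strata can be non-reduced (remark~\ref{rema:singular}).

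Instead we use a lift of Frobenius modulo $p^2$ on the space of sections of $L$, whose derivative divided by $p$ is a Hasse--Witt matrix. Our model is the modular Frobenius lift of Achinger--Zdanowicz~\cite{Achinger-Zdanowicz}. They identify its divided derivative with a higher Hasse--Witt operation and deduce that this operation is generically invertible, as the divided derivative of any Frobenius lift is (see Mehta--Srinivas~\cite{Mehta-Srinivas}). The additional point here is that the divided derivative represents the inverse Cartier operator, and this property survives restriction to \emph{any} subvariety $V$, whether or not $V$ is stable under the lift.

The case where $V$ is the whole linear system has a consequence of a different kind:

\begin{thmx}\label{thm:C}
Let $X$ be a normal projective Frobenius split variety, and let $D$ be a general member of a non-empty complete linear system on $X$. Then away from the base locus, $D$ is normal and $F$-pure, and it is strongly $F$-regular wherever $X$ is.
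\end{thmx}

The Bertini theorem of Schwede--Zhang~\cite{Schwede-Zhang} assumes that the morphism defined by the linear system induces separable extensions of all residue fields. Without that hypothesis, the generic member is well behaved over its own imperfect field of definition, but general members need not even be reduced; see Tanaka~\cite{Tanaka}. Theorem~\ref{thm:C} shows that for complete systems on split varieties the hypothesis can be dropped. The closest earlier result is the one on general fibres of fibrations in~\cite{GLPSTZ}.

In the last section we return to the setting of~\cite{Achinger-Zdanowicz}. Call a smooth projective variety $X$ of dimension $n$ a \emph{Calabi--Yau variety of height one} if $\omega_X$ is trivial and Frobenius is non-zero on $H^n(X,\sO_X)$. Then $H^{n-1}(X,\Omega^1_X)$ carries a higher Hasse--Witt operator, whose definition is recalled in section~\ref{subsec:higher}.

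\begin{thmx}\label{thm:D}
Let $\sX\to S$ be a smooth projective family of Calabi--Yau varieties of height one over a smooth variety, with bijective Kodaira--Spencer map at every point. For $0\leq s\leq\dim S$, the locus where the higher Hasse--Witt operator has stable rank at most $s$ is empty or of pure dimension $s$.
\end{thmx}

The density of the open stratum was proved in~\cite{Achinger-Zdanowicz}, for odd $p$ and under hypotheses on deformations and Hodge cohomology modulo $p^2$.

\section{$p$-linear algebra}
This section contains the two facts about $p$-linear maps that we need. The first will bound the dimension of a stratum from below and the second will bound it from above.

\subsection{Stable rank}
Let $K$ be a field of characteristic $p$, and let $\varphi$ be a $p$-linear endomorphism of a finite-dimensional $K$-vector space $M$. The $K$-spans of the images $\varphi^e(M)$ decrease with $e$. We write $M^{\st}$ for their eventual value and call $\dim M^{\st}$ the \emph{stable rank} of $\varphi$. It is unchanged by extension of $K$, and an equivariant surjection $M\to M'$ maps $M^{\st}$ onto $M'^{\,\st}$.

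If $K$ is algebraically closed, then $M^{\st}$ has a basis of fixed vectors and a $\varphi$-stable complement on which $\varphi$ is nilpotent. In that case $1-\varphi$ is surjective, and its kernel is an $\bF_p$-vector space whose dimension is the stable rank.

\subsection{Purity}
The following is well known (compare Oort~\cite{Oort} and Zink~\cite{Zink}). We recall the proof.

\begin{prop}\label{prop:purity}
Let $\varphi$ be a $p$-linear endomorphism of a vector bundle of rank $g$ on a variety $S$. For $0\leq s\leq g$, the locus $S_{\leq s}$ where the stable rank is at most $s$ is closed, and each of its components has codimension at most $g-s$.
\end{prop}
\begin{proof}
Let $r$ be the stable rank at the generic point. We first show that the stable rank is everywhere at most $r$, and that the locus where it is less than $r$ is closed and of pure codimension one, if it is not empty. For this we may assume that $S$ is normal and affine and that $\varphi$ is given by a matrix $H$.

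The equation $x=Hx^{(p)}$ defines an affine \'etale $S$-scheme $E$. Its geometric fibre at a point of stable rank $t$ has $p^t$ points. By Zariski's main theorem, $E$ is a dense open subscheme of the normalisation $\overline{E}$ of $S$ in the generic fibre of $E$. Since $S$ is normal, the geometric fibres of the finite map $\overline{E}\to S$ have at most $p^r$ points. So the stable rank is at most $r$, and it is less than $r$ exactly on the image of $\overline{E}\smallsetminus E$. As $E$ is affine, this complement has pure codimension one, and hence so does its image.

It follows by noetherian induction that $S_{\leq s}$ is closed. Let $Z$ be one of its components, and put $S_0=S$. As long as the generic stable rank of $S_i\supset Z$ exceeds $s$, we can choose a subvariety $S_{i+1}\supset Z$ of codimension one in $S_i$ with smaller generic stable rank. After at most $g-s$ steps we reach a subvariety of $S_{\leq s}$, which must be $Z$.
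\end{proof}

\subsection{The Cartier operator}
For any $\bF_p$-algebra $R$, there is an additive map
\[
C^{-1}\colon\Omega^1_R\to\Omega^1_R/dR,\qquad a\,db\mapsto a^pb^{p-1}db.
\]
Let $K$ be a finitely generated field extension of $k$. Then $\Omega^1_K=\Omega^1_{K/k}$ has dimension equal to the transcendence degree of $K$. By Cartier's theorem (\cite{Katz:nilpotent}, theorem 7.2), $C^{-1}$ extends to an isomorphism of graded rings from $\Omega^\bullet_K$ to its de Rham cohomology.

\begin{lemm}\label{lemm:wedge}
Let $\alpha_1,\dots,\alpha_m,\beta_1,\dots,\beta_m\in\Omega^1_K$ satisfy $\alpha_i\equiv C^{-1}(\beta_i)$ modulo $dK$. If the $\beta_i$ are linearly independent over $K$, then so are the $\alpha_i$.
\end{lemm}
\begin{proof}
The $\alpha_i$ are closed, and the cohomology class of $\alpha_1\wedge\cdots\wedge\alpha_m$ is $C^{-1}(\beta_1\wedge\cdots\wedge\beta_m)$, which is not zero.
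\end{proof}

\begin{prop}\label{prop:key}
Let $M$ be a finite-dimensional $K$-vector space with a $p$-linear endomorphism $\varphi$. Let $\kappa\colon M\to\Omega^1_K$ be a $K$-linear surjection such that
\begin{equation}\label{eq:cartier}
\kappa(\varphi(x))\equiv C^{-1}(\kappa(x)) \bmod dK
\end{equation}
for all $x$ in a spanning set of $M$. Then $\kappa(M^{\st})=\Omega^1_K$. In particular, the stable rank of $\varphi$ is at least the transcendence degree of $K$.
\end{prop}
\begin{proof}
Both sides of (\ref{eq:cartier}) are $p$-linear in $x$, and $dK$ is a $K^p$-subspace. So (\ref{eq:cartier}) holds for all $x$. Choose $x_1,\dots,x_m$ whose images under $\kappa$ form a basis of $\Omega^1_K$. By lemma~\ref{lemm:wedge} and induction on $e$, the images of $\varphi^e(x_1),\dots,\varphi^e(x_m)$ also form a basis. For large $e$, these elements lie in $M^{\st}$.
\end{proof}

\section{Families of divisors}
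In this section we prove theorem~\ref{thm:A}. Throughout, $X$ is a projective variety of dimension $n$ and $L$ is a line bundle on $X$. We regard $H^0(X,L)$ as an affine space and fix a basis $f_1,\dots,f_N$ of it.

\subsection{Hasse--Witt operators}
Let $I\subset\sO_X$ be a non-zero coherent ideal, let $U$ be the complement of its zero locus, and put
\[
M_I=H^n(X,I\otimes L^{-1}).
\]
The $p$-th power map $I\otimes L^{-1}\to I\otimes L^{-p}$ induces a $p$-linear map on cohomology, which we write as $x\mapsto x^p$. For a $k$-algebra $R$ and an element $f\in R\otimes H^0(X,L)$, define a $p$-linear endomorphism of $R\otimes M_I$ by
\[
\varphi_f(c\otimes x)=c^pf^{p-1}x^p.
\]
The universal $f$ gives a $p$-linear endomorphism of a trivial vector bundle on $H^0(X,L)$. We write $r_I(f)$ for its stable rank at a point $f$, and $r_I(V)$ for its stable rank at the generic point of a subvariety $V$. By proposition~\ref{prop:purity}, we have $r_I(f)=r_I(V)$ for general $f\in V$.

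When $I=\sO_X$ we omit it from the notation. Since $\sO_X/I$ is supported in dimension less than $n$, the natural map
\[
q\colon M_I\to M=H^n(X,L^{-1})
\]
is surjective. It commutes with the operators $\varphi_f$.

\begin{lemm}\label{lemm:artin-schreier}
If $f\in H^0(X,L)$ is a non-zero section with divisor $D$, then
\[
r_I(f)=\dim_{\bF_p}H^n_c(U\smallsetminus D,\bF_p).
\]
\end{lemm}
\begin{proof}
Multiplication by $f$ identifies $I\otimes L^{-1}$ with the ideal $J=I\cdot\sO_X(-D)$, and $\varphi_f$ with the $p$-th power map $F$ on $H^n(X,J)$. Let $j$ be the inclusion of $U\smallsetminus D$ in $X$. The sequence of \'etale sheaves
\[
0\longrightarrow j_!\bF_p\longrightarrow J\xrightarrow{1-F}J\longrightarrow 0
\]
is exact. Indeed, on $U\smallsetminus D$ it is the Artin--Schreier sequence, and at the remaining points $1-F$ is bijective on the stalk of $J$ by Hensel's lemma. As $1-F$ is surjective on $H^{n-1}(X,J)$, the group $H^n_c(U\smallsetminus D,\bF_p)$ is the kernel of $1-F$ on $H^n(X,J)$.
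\end{proof}

\subsection{The Frobenius lift}
Let $K$ be a field extension of $k$, and let $f=\sum_i a_if_i$ with $a_i\in K$. Put $df=\sum_i da_i\otimes f_i$, an element of $\Omega^1_K\otimes_k H^0(X,L)$. Linear forms on spaces of sections will be extended to such tensor products by linearity.

\begin{lemm}\label{lemm:lift}
Let $\ell$ and $\ell'$ be linear forms on $H^0(X,L)$ and $H^0(X,L^p)$ such that $\ell'(h^p)=\ell(h)^p$ for all $h\in H^0(X,L)$. Then
\[
\ell'(f^{p-1}df)\equiv C^{-1}(\ell(df)) \bmod dK.
\]
\end{lemm}
\begin{proof}
Consider the homogeneous polynomial
\[
P(t_1,\dots,t_N)=\frac1p\Big(\big(\textstyle\sum_i t_i\big)^p-\sum_i t_i^p\Big)\in\bZ[t_1,\dots,t_N].
\]
Its differential is $(\sum_i t_i)^{p-1}\sum_i dt_i-\sum_i t_i^{p-1}dt_i$. Substituting $t_i=a_if_i$, with the $f_i$ treated as constants, and applying $\ell'$, we get
\begin{equation}\label{eq:lift}
\ell'(f^{p-1}df)=\sum_i\ell(f_i)^p\,a_i^{p-1}da_i+d\big(\ell'(P(a_1f_1,\dots,a_Nf_N))\big).
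\end{equation}
The sum on the right represents $C^{-1}(\ell(df))$.
\end{proof}

\begin{rema}
Let $\ell_1,\dots,\ell_N$ be the basis dual to $f_1,\dots,f_N$, and suppose that each $\ell_i$ has a partner $\ell'_i$ as in the lemma. (This is so if $X$ is Frobenius split; see section~\ref{subsec:invertible}.) Put $\delta_i=\ell_i'(P(a_1f_1,\dots,a_Nf_N))$. Then $a_i\mapsto a_i^p+p\delta_i$ is a lift of Frobenius on $W_2(k)[a_1,\dots,a_N]$, and (\ref{eq:lift}) says that its derivative divided by $p$ sends $da_i$ to $\ell_i'(f^{p-1}df)$. This is the lift mentioned in the introduction.
\end{rema}

\subsection{The inequality}\label{subsec:inequality}
Assume that $H^n_c(U,\bF_p)\neq0$. By lemma~\ref{lemm:artin-schreier}, applied to the section $1$ of $\sO_X$, the $p$-th power map on $H^n(X,I)$ is not nilpotent. So we can choose a non-zero linear form
\[
\lambda\colon H^n(X,I)\to k\quad\text{with}\quad\lambda(y^p)=\lambda(y)^p .
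\]
Let $V\subset H^0(X,L)$ be a subvariety, $K$ its function field and $f=\sum_i a_if_i$ its generic point. Define a $K$-linear map
\[
\kappa\colon K\otimes M_I\to\Omega^1_K,\qquad \kappa(x)=\sum_i\lambda(f_ix)\,da_i\quad\text{for }x\in M_I.
\]

\begin{theo}\label{theo:inequality}
The map $\kappa$ sends the stable part of $K\otimes M_I$ under $\varphi_f$ onto $\Omega^1_K$. In particular, $r_I(V)\geq\dim V$.
\end{theo}
\begin{proof}
We check the hypotheses of proposition~\ref{prop:key}. For a non-zero section $h$ of $L$, the map $h\colon I\otimes L^{-1}\to I$ is injective and its cokernel is supported in dimension less than $n$. It is therefore surjective on $H^n$, and so the linear form $x\mapsto\lambda(hx)$ on $M_I$ is non-zero. Thus the forms $x\mapsto\lambda(f_ix)$ are linearly independent. Hence the image of $\kappa$ contains every $da_i$, and these span $\Omega^1_K$.

Now fix $x\in M_I$, and define linear forms on $H^0(X,L)$ and $H^0(X,L^p)$ by
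\[
\ell(h)=\lambda(hx),\qquad\ell'(h)=\lambda(hx^p).
\]
Then $\ell'(h^p)=\lambda((hx)^p)=\ell(h)^p$. Moreover $\kappa(x)=\ell(df)$ and $\kappa(\varphi_f(x))=\ell'(f^{p-1}df)$. So (\ref{eq:cartier}) follows from lemma~\ref{lemm:lift}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:A}]
Let $I$ be the ideal of $X\smallsetminus U$. Apply theorem~\ref{theo:inequality} to the affine cone over $V$, and use lemma~\ref{lemm:artin-schreier}.
\end{proof}

\begin{coro}\label{coro:asymptotic}
Let $X$ be normal and let $A$ be an ample line bundle. There is a constant $c$ with the following property. If $L=A^d$ with $d\geq1$, and $0\leq s\leq h^n(X,L^{-1})$, then every component $Z$ of the locus $r(f)\leq s$ in $H^0(X,L)$ satisfies
\[
|\dim Z-s|\leq c\,d^{n-1}.
\]
\end{coro}
\begin{proof}
Choose a separating transcendence basis $x_1,\dots,x_n$ of $k(X)$. Let $B$ be a reduced divisor containing the zeros and poles of the $x_i$, and put $I=\sO_X(-B)$. Then $\bigwedge_i dx_i/x_i$ is a non-zero section of $\omega_X(B)$ fixed by the Cartier operator. By duality, Frobenius is not nilpotent on $H^n(X,I)$, and so theorem~\ref{theo:inequality} applies. The kernel of $q$ is a quotient of $H^{n-1}(B,L^{-1}|_B)$. Therefore
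\[
\dim Z\leq r_I(Z)\leq r(Z)+\dim\ker(q)\leq s+O(d^{n-1}).
\]
On the other hand, proposition~\ref{prop:purity} gives $\dim Z\geq s+h^0(X,L)-h^0(X,\omega_X\otimes L)$, and the difference of the last two terms is $O(d^{n-1})$.
\end{proof}

\section{The $p$-rank stratification}
We now prove theorem~\ref{thm:B}. In this section $X$ is normal, $g=h^n(X,L^{-1})$, and $Z_s\subset H^0(X,L)$ denotes the closed cone where $r(f)\leq s$.

\subsection{Ordinary boundaries}\label{subsec:boundaries}
We first justify the examples given in the introduction.
\begin{enumerate}[label=(\roman*)]
\item On a toric variety, the complement of the torus is anticanonical. It is an ordinary boundary because $H^n_c(\bG_{\mathrm m}^n,\bF_p)=\bF_p$.
\item If $\omega_X$ is trivial and Frobenius is non-zero on $H^n(X,\sO_X)$, then $B=0$ is an ordinary boundary. This includes ordinary abelian varieties.
\item Suppose $X$ is Frobenius split compatibly with a reduced anticanonical divisor $B$. Then Frobenius is injective on $H^n(X,\sO_X(-B))=H^n(X,\omega_X)\neq0$, and so $B$ is an ordinary boundary.
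\item Let $G$ be a semisimple group and $P$ a reduced parabolic subgroup. Knutson--Lam--Speyer~\cite{KLS} show that the projected Richardson subvarieties of $G/P$ are normal and simultaneously compatibly split. They also show that on each of them the sum of the projected Richardson divisors is anticanonical (\cite{KLS}, lemma 5.4). So (iii) applies to all these varieties, among which are $G/P$ itself and its Schubert varieties.
\end{enumerate}

\subsection{The dimensions of the strata}
We state the upper bound in a form which will also serve for singular divisors.

\begin{prop}\label{prop:subspace}
Let $B$ be an ordinary boundary on $X$, and put $I=\sO_X(-B)$. Let $W\subset H^0(X,L)$ be a linear subspace containing $H^0(X,I\otimes L)$. Then every subvariety $V\subset W$ satisfies
\[
\dim V\leq\dim W-g+r(V).
\]
\end{prop}
\begin{proof}
We use the notation of section~\ref{subsec:inequality}. Since $I\cong\omega_X$, the space $H^n(X,I)$ is a line and $\lambda$ is a non-zero multiple of the trace map. So duality (\cite{Hartshorne}, III.7.5) and the normality of $X$ give
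\[
M_I^\vee=\Hom(I\otimes L^{-1},I)=H^0(X,L),\qquad M^\vee=\Hom(L^{-1},I)=H^0(X,I\otimes L).
\]
Here a section $h$ of $L$ corresponds to the form $x\mapsto\lambda(hx)$, and the transpose of $q\colon M_I\to M$ is the inclusion of $H^0(X,I\otimes L)$ in $H^0(X,L)$. Therefore $q$ factors through the restriction map $M_I=H^0(X,L)^\vee\to W^\vee$. So does $\kappa$, because $df$ lies in $\Omega^1_K\otimes W$. It is thus enough to show that
\[
(\kappa,q)\colon K\otimes M_I\longrightarrow\Omega^1_K\oplus\big((K\otimes M)/(K\otimes M)^{\st}\big)
\]
is surjective, the target having dimension $\dim V+g-r(V)$.

By theorem~\ref{theo:inequality}, the stable part of $K\otimes M_I$ maps onto $\Omega^1_K\oplus0$. Since $q$ is surjective, so is $(\kappa,q)$.
\end{proof}

\begin{theo}\label{theo:strata}
Suppose $X$ has an ordinary boundary, and let $0\leq s\leq g$. Then $Z_s$ is non-empty, and each of its components $Z$ satisfies $\dim Z=N-g+s$ and $r(Z)=s$.
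\end{theo}
\begin{proof}
As $\varphi_0=0$, the cone $Z_s$ contains the origin. Proposition~\ref{prop:purity} and proposition~\ref{prop:subspace}, with $W=H^0(X,L)$, give
\[
N-g+s\leq\dim Z\leq N-g+r(Z)\leq N-g+s.\qedhere
\]
\end{proof}

Part (i) of theorem~\ref{thm:B} follows by passing to the projectivisation of $Z_s$ and applying lemma~\ref{lemm:artin-schreier}.

\subsection{Smooth members}

\begin{theo}\label{theo:smooth}
Suppose that $X$ is smooth, that $L$ is very ample, and that for each closed point $x\in X$ there is an ordinary boundary of multiplicity at least two at $x$. Then the general point of each component of $Z_s$ is a non-zero section with smooth divisor.
\end{theo}
\begin{proof}
For a closed point $x$ with ideal $\mathfrak m_x$, put $W_x=H^0(X,\mathfrak m_x^2\otimes L)$. It has dimension $N-n-1$ because $L$ is very ample. Let $Z$ be a component of $Z_s$, and consider the closed subset
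\[
\Sigma=\{(f,x)\in Z\times X: f\in W_x\}.
\]
Its image in $Z$ is closed, and we must show that this image is not all of $Z$.

If it were, some fibre $Z\cap W_x$ of $\Sigma\to X$ would have a component $V$ with $\dim V\geq\dim Z-n$. Choose an ordinary boundary whose ideal $I$ is contained in $\mathfrak m_x^2$. Then $W_x$ contains $H^0(X,I\otimes L)$. So proposition~\ref{prop:subspace} and theorem~\ref{theo:strata} give
\[
\dim V\leq(N-n-1)-g+s=\dim Z-n-1,
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:B}\textup{(ii)}]
An ample line bundle on $G/P$ is very ample. The boundary $B$ of section~\ref{subsec:boundaries}(iv) is ample, and hence connected since $n\geq2$. It is reducible because it contains both a Schubert divisor and an opposite Schubert divisor. So it has a point of multiplicity at least two, which $G$ can move to any given point. Now apply theorems~\ref{theo:strata} and~\ref{theo:smooth}.
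\end{proof}

\begin{rema}\label{rema:singular}
The smoothness assertion does not extend to all toric varieties. Let $p=3$, and consider the complete system $f=a+bx+cy+d/(xy)$ on the toric surface attached to its Newton polygon. Here $g=1$, and the Hasse--Witt matrix is the constant term of $f^2$, which is $a^2$. So $Z_0$ is the hyperplane $a=0$. Its general member is singular at the point where $bx=cy=d/(xy)$.
\end{rema}

\section{Bertini's theorem on Frobenius split varieties}
In this section $X$ is normal and projective, and $\sigma\colon F_*\sO_X\to\sO_X$ is a splitting of Frobenius. It need not come from an ordinary boundary. We assume $N\geq1$.

\subsection{Generic invertibility}\label{subsec:invertible}
Tensoring $\sigma$ with $L$ gives a $p^{-1}$-linear map $\sigma\colon H^0(X,L^p)\to H^0(X,L)$ with $\sigma(h^p)=h$. Let $\ell_1,\dots,\ell_N$ be the basis dual to $f_1,\dots,f_N$, and define linear forms on $H^0(X,L^p)$ by $\ell_i'(h)=\ell_i(\sigma(h))^p$. Then we have
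\begin{equation}\label{eq:sigma}
\ell_i'(h^p)=\ell_i(h)^p\quad\text{and}\quad\sigma(h')^p=\sum_i\ell'_i(h')f_i^p
\end{equation}
for all sections $h$ of $L$ and $h'$ of $L^p$. For $f=\sum_i a_if_i$, let $H(f)$ be the matrix with entries $H_{ij}(f)=\ell_i'(f^{p-1}f_j)$.

\begin{prop}\label{prop:invertible}
The polynomial $\det H(f)\in k[a_1,\dots,a_N]$ is not zero.
\end{prop}
\begin{proof}
Let $K=k(a_1,\dots,a_N)$. By lemma~\ref{lemm:lift}, we have $\sum_jH_{ij}(f)\,da_j\equiv C^{-1}(da_i)$ modulo $dK$. By lemma~\ref{lemm:wedge}, these $N$ forms are linearly independent.
\end{proof}

\subsection{Splitting the relative Frobenius}
Let $\Spec(R)\subset X$ be a non-empty affine open subset on which one of the $f_i$ generates $L$, and use that section to trivialise $L$ there.

\begin{lemm}\label{lemm:relative}
Let $K$ be a field extension of $k$, and let $f\in K\otimes H^0(X,L)$ satisfy $\det H(f)\neq0$. Put $T=(K\otimes R)/(f)$. Then for every $e\geq1$, the relative Frobenius $T\otimes_{K,F^e}K\to T$ splits as a map of modules over its source.
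\end{lemm}
\begin{proof}
The $e$-th relative Frobenius is a composite of base changes of the first, so we may take $e=1$. It is then the natural map
\[
T_1=(K\otimes R^p)/(f^p)\longrightarrow T.
\]
Define a $(K\otimes R^p)$-linear map $\rho\colon K\otimes R\to K\otimes R^p$ by $\rho(c\otimes r)=c\otimes\sigma(r)^p$. The map $h\mapsto\rho(f^{p-1}h)$ sends the ideal $(f)$ into $(f^p)$, and so induces a $T_1$-linear map $\Psi\colon T\to T_1$. By (\ref{eq:sigma}),
\[
\Psi(f_j)=\sum_iH_{ij}(f)f_i^p.
\]
As $H(f)$ is invertible, the image of $\Psi$ contains every $f_i^p$, and one of these is $1$. Choose $u\in T$ with $\Psi(u)=1$. Then $h\mapsto\Psi(uh)$ is a splitting.
\end{proof}

In the language of Hashimoto~\cite{Hashimoto}, the map $K\to T$ is $F$-pure. The way we pass from this to the geometric generic fibre is in the spirit of~\cite{Hashimoto} and~\cite{GLPSTZ}.

\begin{proof}[Proof of theorem~\ref{thm:C}]
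The complement of the base locus is covered by finitely many open subsets $\Spec(R)$ as above. So is its intersection with the strongly $F$-regular locus of $X$, which is open. We may therefore work on one such subset. A general $f\in H^0(X,L)$ has $\det H(f)\neq0$ by proposition~\ref{prop:invertible}, and then lemma~\ref{lemm:relative} with $K=k$ shows that $R/(f)$ is $F$-pure.

For the other two properties, take $K=k(a_1,\dots,a_N)$ and $f=\sum_ia_if_i$. Since one of the $f_i$ is $1$, the ring $R[a_1,\dots,a_N]/(f)$ is a polynomial ring over $R$, and $T$ is a localisation of it. If $T=0$, then a general divisor does not meet $\Spec(R)$. Otherwise $T$ is a normal domain, and it is strongly $F$-regular if $R$ is.

By lemma~\ref{lemm:relative}, each ring $T\otimes_KK^{1/p^e}$ is isomorphic to a subring of $T$ which is a direct summand. Normality and strong $F$-regularity both pass to such subrings (for the latter, see~\cite{Hochster-Huneke}, theorem 3.1). They also ascend along \'etale maps. Any finite extension $K'$ of $K$ lies in a finite separable extension $K''$ of some $K^{1/p^e}$, and $T\otimes_KK'$ is a direct summand of $T\otimes_KK''$. Hence $T$ is geometrically normal over $K$, and it is geometrically strongly $F$-regular if $R$ is strongly $F$-regular.

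Finally, if the generic fibre of a morphism of finite type to a variety has one of these two geometric properties, then so do all the fibres over a dense open subset. For normality this is~\cite{EGA}, 9.9.4, and for strong $F$-regularity it is the property (A2P) established in~\cite{Schwede-Zhang}.
\end{proof}

\begin{rema}
Both hypotheses are needed. The incomplete system spanned by $x_0^p,\dots,x_n^p$ on $\bP^n$ has no reduced member, and the complete pencil of a quasi-elliptic fibration over $\bP^1$ has no normal member.

When $X$ is a smooth surface, the theorem says that $D$ is smooth away from the base locus. This is false in dimension three. Let $X$ be the blow-up of $(\bP^1)^3$, with coordinates $w,z,t$, along the smooth curve $w=z^p-t=0$. It is Frobenius split because the centre has codimension two and lies in the toric boundary. The fibres of $t$ form a complete pencil without base points, whose general member has the singularity $uw=(z-t^{1/p})^p$.
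\end{rema}

\section{Moduli of Calabi--Yau varieties}
We end by proving theorem~\ref{thm:D}. The role of $df$ is now played by the Kodaira--Spencer class.

\subsection{The higher Hasse--Witt operator}\label{subsec:higher}
Let $\pi\colon\sX\to S$ be a smooth projective morphism of noetherian $k$-schemes whose geometric fibres are Calabi--Yau varieties of height one and dimension $n$. The sheaf $d\sO_{\sX}\subset\Omega^1_{\sX/S}$ is a vector bundle on the Frobenius twist of $\sX$, and its formation commutes with base change. The geometric fibres are Frobenius split, so its cohomology on each of them vanishes in all degrees (\cite{Achinger-Zdanowicz}, \S2.3). Hence $R\pi_*(d\sO_{\sX})=0$, and we can define a $p$-linear operator
\[
\varphi\colon R^{n-1}\pi_*\Omega^1_{\sX/S}\xrightarrow{C^{-1}}R^{n-1}\pi_*\big(\Omega^1_{\sX/S}/d\sO_{\sX}\big)\xleftarrow{\ \sim\ }R^{n-1}\pi_*\Omega^1_{\sX/S}.
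\]
It is compatible with the base change maps. This is the operator meant in theorem~\ref{thm:D}. It is a version of the first higher Hasse--Witt operation of Katz~\cite{Katz:algebraic}.

\begin{prop}\label{prop:CY}
Let $K$ be a finitely generated extension of $k$, and let $X/K$ be geometrically a Calabi--Yau variety of height one. If the Kodaira--Spencer map $(\Omega^1_K)^\vee\to H^1(X,T_{X/K})$ is injective, then the stable rank of $\varphi$ on $M=H^{n-1}(X,\Omega^1_{X/K})$ is at least the transcendence degree of $K$.
\end{prop}
\begin{proof}
After a finite separable extension of $K$, we can choose a generator $\eta$ of $H^n(X,\sO_X)$ fixed by Frobenius. The boundary map of the exact sequence
\begin{equation}\label{eq:forms}
0\longrightarrow\sO_X\otimes_K\Omega^1_K\longrightarrow\Omega^1_{X/k}\longrightarrow\Omega^1_{X/K}\longrightarrow0
\end{equation}
has the form $x\mapsto\eta\otimes\kappa(x)$ for a $K$-linear map $\kappa\colon M\to\Omega^1_K$. As $\omega_X$ is trivial, the pairing $H^1(X,T_{X/K})\times M\to K\eta$ is perfect. Under it $\kappa$ is, up to sign, the transpose of the Kodaira--Spencer map. So $\kappa$ is surjective, and by proposition~\ref{prop:key} it remains to prove (\ref{eq:cartier}).

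Let $\sO'\subset\sO_X$ be the kernel of $d_{X/K}$. It is the isomorphic image of $\sO_X\otimes_{K,F}K$ under $h\otimes c\mapsto ch^p$. Dividing (\ref{eq:forms}) by exact forms gives an exact sequence of Zariski sheaves
\begin{equation}\label{eq:quotient}
0\longrightarrow Q\longrightarrow\Omega^1_{X/k}/d\sO_X\longrightarrow\Omega^1_{X/K}/d\sO_X\longrightarrow0,
\end{equation}
where $Q$ is the cokernel of the map $d\colon\sO'\to\sO_X\otimes_K\Omega^1_K$ sending $ch^p$ to $h^p\otimes dc$. The group $H^n(X,\sO')$ consists of the classes $\eta\otimes c$ with $c\in K$, and $d$ sends such a class to $\eta\otimes dc$ because $\eta$ is fixed by Frobenius. Since $H^n(X,-)$ is right exact, we obtain
\[
H^n(X,Q)=\Omega^1_K/dK.
\]

There are two maps of exact sequences from (\ref{eq:forms}) to (\ref{eq:quotient}), namely the projection and $C^{-1}$. On $H^n$ of the left-hand terms, the first sends $\eta\otimes\beta$ to the class of $\beta$. The second sends it to $C^{-1}(\beta)$, again because $\eta$ is fixed. Now let $x\in M$. By the definition of $\varphi$, the projection of $\varphi(x)$ equals $C^{-1}(x)$ in $H^{n-1}(X,\Omega^1_{X/K}/d\sO_X)$. Applying the boundary map of (\ref{eq:quotient}) to both sides gives (\ref{eq:cartier}).
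\end{proof}

\subsection{The dimensions of the strata}

\begin{proof}[Proof of theorem~\ref{thm:D}]
Every fibre satisfies $h^{n-1}(\Omega^1)=h^1(T)=\dim S$. So $R^{n-1}\pi_*\Omega^1_{\sX/S}$ is a vector bundle of rank $\dim S$ whose formation commutes with base change. Let $Z$ be a component of the locus where the stable rank of $\varphi$ is at most $s$. Proposition~\ref{prop:purity} gives $\dim Z\geq s$.

Let $K$ be the function field of $Z$, and let $X$ be the fibre of $\sX$ over $\Spec(K)$. The Kodaira--Spencer map of $X/K$ is the restriction of that of $\sX/S$ to the subspace $(\Omega^1_K)^\vee$ of $T_S\otimes K$, and so it is injective. Proposition~\ref{prop:CY} now gives $\dim Z\leq s$.
\end{proof}

\frenchspacing
\begin{thebibliography}{99}

\bibitem{Achinger-Zdanowicz}
P. Achinger and M. Zdanowicz. Serre--Tate theory for Calabi--Yau varieties. \emph{J. Reine Angew. Math.}, 780:139--196, 2021.

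\bibitem{Adolphson-Sperber}
A. Adolphson and S. Sperber. $A$-hypergeometric series and the Hasse--Witt matrix of a hypersurface. \emph{Finite Fields Appl.}, 41:55--63, 2016.

\bibitem{Faber-vdGeer}
C. Faber and G. van der Geer. Complete subvarieties of moduli spaces and the Prym map. \emph{J. Reine Angew. Math.}, 573:117--137, 2004.

\bibitem{Glass-Pries}
D. Glass and R. Pries. Hyperelliptic curves with prescribed $p$-torsion. \emph{Manuscripta Math.}, 117:299--317, 2005.

\bibitem{GLPSTZ}
Y. Gongyo, Z. Li, Z. Patakfalvi, K. Schwede, H. Tanaka, and R. Zong. On rational connectedness of globally $F$-regular threefolds. \emph{Adv. Math.}, 280:47--78, 2015.

\bibitem{EGA}
A. Grothendieck. \'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie. \emph{Publ. Math. IH\'ES}, 28, 1966.

\bibitem{Hartshorne}
R. Hartshorne. \emph{Algebraic geometry}. Springer, 1977.

\bibitem{Hashimoto}
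M. Hashimoto. $F$-pure homomorphisms, strong $F$-regularity, and $F$-injectivity. \emph{Comm. Algebra}, 38:4569--4596, 2010.

\bibitem{Hochster-Huneke}
M. Hochster and C. Huneke. Tight closure and strong $F$-regularity. \emph{M\'em. Soc. Math. France}, 38:119--133, 1989.

\bibitem{HLYY}
A. Huang, B. Lian, S.-T. Yau, and C. Yu. Hasse--Witt matrices, unit roots and period integrals. \emph{Math. Ann.}, 387, 2023.

\bibitem{Illusie}
L. Illusie. Ordinarit\'e des intersections compl\`etes g\'en\'erales. In \emph{The Grothendieck Festschrift, Vol. II}, pages 376--405. Birkh\"auser, 1990.

\bibitem{Katz:nilpotent}
N. Katz. Nilpotent connections and the monodromy theorem. \emph{Publ. Math. IH\'ES}, 39:175--232, 1970.

\bibitem{Katz:algebraic}
N. Katz. Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration). \emph{Invent. Math.}, 18:1--118, 1972.

\bibitem{KLS}
A. Knutson, T. Lam, and D. Speyer. Projections of Richardson varieties. \emph{J. Reine Angew. Math.}, 687:133--157, 2014.

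\bibitem{Koblitz}
N. Koblitz. $p$-adic variation of the zeta-function over families of varieties defined over finite fields. \emph{Compositio Math.}, 31:119--218, 1975.

\bibitem{Mehta-Srinivas}
V. B. Mehta and V. Srinivas. Varieties in positive characteristic with trivial tangent bundle. \emph{Compositio Math.}, 64:191--212, 1987.

\bibitem{Miller}
L. Miller. \"Uber gew\"ohnliche Hyperfl\"achen. I. \emph{J. Reine Angew. Math.}, 282:96--113, 1976.

\bibitem{Norman-Oort}
P. Norman and F. Oort. Moduli of abelian varieties. \emph{Ann. of Math.}, 112:413--439, 1980.

\bibitem{Oort}
F. Oort. Subvarieties of moduli spaces. \emph{Invent. Math.}, 24:95--119, 1974.

\bibitem{Pries-Zhu}
R. Pries and H. J. Zhu. The $p$-rank stratification of Artin--Schreier curves. \emph{Ann. Inst. Fourier}, 62:707--726, 2012.

\bibitem{Schwede-Zhang}
K. Schwede and W. Zhang. Bertini theorems for $F$-singularities. \emph{Proc. Lond. Math. Soc.}, 107:851--874, 2013.

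\bibitem{Tanaka}
H. Tanaka. Bertini theorems admitting base changes. arXiv:2208.00254.

\bibitem{Zink}
T. Zink. On the slope filtration. \emph{Duke Math. J.}, 109:79--95, 2001.

\end{thebibliography}
\end{document}
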